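\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\Fqbar}{\overline{\mathbb F}_q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}
\newcommand{\BB}{\mathbf B}
\newcommand{\bt}{\mathbf t}
\newcommand{\bs}{\mathbf s}
\newcommand{\bz}{\mathbf z}
\newcommand{\bk}{{\boldsymbol\kappa}}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Mel}{\mathfrak M}
\newcommand{\cB}{\mathcal B}
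\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sN}{\mathsf N}
\newcommand{\sR}{\mathsf R}
\newcommand{\wT}{\widetilde T}
\newcommand{\wB}{\widetilde B}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\SBim}{\mathsf{SBim}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\cEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\title[Mirror symmetry for mixed Hodge numbers]{Graded sheaves, Soergel bimodules, and mirror symmetry for mixed Hodge numbers of character varieties}
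\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the generic character varieties of a punctured surface for two Langlands dual semisimple groups have the same stringy mixed Hodge numbers. This establishes the mixed Hodge form of the Hausel--Thaddeus mirror symmetry conjecture in every type and genus, for regular monodromy at the punctures. It follows from a formula for the weight-graded stringy cohomology in terms of Soergel bimodules. To obtain the formula, we extend to surfaces the method by which Ho and Li computed the trace of the graded Hecke category. We then interpret their Koszul duality as a Mellin transform and show that its torsion part is the cohomology of the generic fiber.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $G$ be a connected complex semisimple group and $G^\vee$ its Langlands dual. Hausel and Thaddeus~\cite{HT} proposed that moduli spaces of Higgs bundles for dual groups are mirror to each other, and hence have the same stringy Hodge numbers. Hausel~\cite{H} carried the proposal over to character varieties. Their cohomology is not pure, and the strongest form of the conjecture asks for an equality of stringy \emph{mixed Hodge polynomials}, which record degree and weight separately. Both papers give precise statements for $SL_n$ and $PGL_n$. In other types the moduli spaces of a closed curve are singular, and one obtains orbifolds by puncturing the curve and prescribing generic monodromy.

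For Higgs bundles, the case of $SL_n$ and $PGL_n$ is a theorem of Groechenig--Wyss--Ziegler~\cite{GWZ1}, refined by Maulik--Shen~\cite{MS}. Parabolic versions are known in type $A$~\cite{GO,Sh} and in types $B$ and $C$~\cite{WWW}. For arbitrary groups, anisotropic Hitchin fibers are compared in~\cite{GWZ2}. For character varieties of surfaces, the main tool has been point counting, see~\cite{HLR} for $GL_n$ and~\cite{KNWG} for other groups. A point count is an alternating sum over cohomological degrees, so for these varieties it does not even determine the Betti numbers. This leaves the following questions.
\begin{enumerate}
\item How does one describe the cohomology of a generic character variety, with its weights, for arbitrary $G$?
\item Do the stringy mixed Hodge numbers for $G$ and $G^\vee$ agree?
\item Which classes for $G^\vee$ correspond to the twisted sectors for $G$?
\end{enumerate}
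We answer these questions for all semisimple groups, in every genus, for generic regular monodromy at any positive number of punctures.

\subsection{The approach}

\subsubsection{Gluing Hecke categories}
Ho and Li~\cite{HL2} compute the trace of the category of complexes of Soergel bimodules by geometry. They realize this category by graded sheaves on $B\backslash G/B$, and they regard $B\backslash G/B$ as the stack of local systems on an interval with flags at its ends. Intervals can then be glued, because the K\"unneth formula holds for stacks with finitely many points. We use this idea one dimension higher and in the opposite direction, to compute geometry by Soergel bimodules. A surface with boundary is a polygon glued along intervals. This expresses the Borel--Moore homology of the stack $Y$ of local systems with flags on the boundary as a derived tensor product of spaces of bimodule maps.

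\subsubsection{Koszul duality and generic monodromy}
On $Y$ the eigenvalues of the boundary monodromies range over a torus, and a character variety is a single fiber. Soergel bimodules cannot select a point of this torus. We instead apply the Koszul duality of~\cite[\S4.1]{HL2}, which replaces the odd cohomology classes of the torus by polynomial variables. Our main geometric result says that the cohomology of a generic fiber is the part of the Koszul dual on which $H^{>0}(\BB G)$ acts nilpotently.

\subsubsection{Twisted sectors and endoscopy}
Twisted sectors are labeled by torsion points $s$ of a maximal torus $T$. The monodromy of the cohomology as the eigenvalues vary is labeled by torsion points $\kappa$ of the dual torus. We use a Hecke category which carries both labels. By work of Lusztig--Yun~\cite{LY}, it is governed by the roots $\alpha$ with $\alpha(s)=1=\alpha^\vee(\kappa)$. This condition is self-dual.

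\begin{rmk}
That the Hecke category defines a field theory related to the homology of character stacks is due to Ben-Zvi--Nadler and Ben-Zvi--Gunningham--Nadler~\cite{BN,BGN}, and~\cite{BN} contains a Langlands duality for the unipotent theory. Stratifying by relative positions of flags goes back to Mellit~\cite{M} for $GL_n$, and regluing by a torus along an arc to Fock--Goncharov~\cite{FG}. The exchange of twisted sectors with endoscopic summands is familiar for Higgs bundles from~\cite{HT,GWZ2,MS}. For recent work in nearby directions, see~\cite{FGZ} on stringy invariants of character varieties of abelian groups and~\cite{Su} on $P=W$ for reductive groups. Our proof uses neither Higgs bundles nor $P=W$.
\end{rmk}

\subsection{Notation and conventions}

\subsubsection{Groups and surfaces}
Fix $T\subset B\subset G$, with root datum $(X^*,\Phi,X_*,\Phi^\vee)$, positive roots $\Phi^+$, Weyl group $W$ and rank $r$. We write $\BB H$ for the classifying stack of a group $H$, and $H[d]$ for the locus of elements of order dividing $d$. Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $k\geq1$ boundary circles. We assume that $h=2g+k-2$ is positive.

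\subsubsection{Algebraic geometry}
Coefficients are in $\kk=\overline{\mathbb Q}_\ell$. In \S\S\ref{sec:gluing} and~\ref{sec:generic} we work with Artin stacks of finite type over $\Fqbar$, of characteristic $p\nmid\ell|W|$, and we enlarge $q$ as needed. The dualizing complex is $\omega$.

We use the graded sheaves of~\cite{HL1}, see also~\cite[\S1.3.2]{HL2}. They form a six-functor formalism of stable $\infty$-categories enriched in the category $\Vect^\gr$ of graded complexes. A mixed complex defines a graded sheaf, compatibly with the six functors. The enriched $\cHom$ between two such objects is the usual geometric Hom complex, with a grading that induces the Frobenius weights on cohomology. We put $C^*(Y,\cF)=\cHom(\kk_Y,\cF)$ and $C^*(Y)=C^*(Y,\kk_Y)$.

\subsubsection{Grading conventions}
``Bigraded'' refers to cohomological degree and weight. The shift $\{n\}=[2n](n)$ lowers both by $2n$. An object of $\Vect^\gr$ is \emph{pure} if $H^i$ has weight $i$ for all $i$. We regard ordinary graded vector spaces as pure objects. Thus $R=\Sym(X^*\otimes\kk)=H^*(\BB T)$ is generated in degree and weight $2$. Let $\mm$ be the augmentation ideal of $R^W=H^*(\BB G)$. The subscript $\tors$ denotes the $\mm$-power torsion.

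\subsection{The main players}

\subsubsection{Generic character varieties}
Call $\bt=(t_1,\dots,t_k)\in T^k$ \emph{generic} if each $t_j$ has centralizer $T$, and if $\prod_jw_j(t_j)\notin[L,L]$ for all $w_1,\dots,w_k\in W$ and all proper Levi subgroups $L\supset T$. Such tuples form a dense open set. Put
\[
M_G(\bt)=\Big[\Big\{(a_i,b_i,c_j)\in G^{2g+k}\ :\ c_j\text{ is conjugate to }t_j,\ \prod_i[a_i,b_i]\prod_jc_j=1\Big\}\Big/G\Big].
\]
For generic $\bt$ this is a smooth symplectic Deligne--Mumford stack of dimension $(2g-2)r+h|\Phi|$, see~\cite[\S9]{B} and~\cite{KNWG}. We do not divide the stabilizers by the center of $G$.

\subsubsection{Stringy cohomology}
Let $IM$ be the inertia stack of $M=M_G(\bt)$. For a component $Z$ of $IM$, put $c_Z=\dim M-\dim Z$. Since $M$ is symplectic, the age of $Z$ is $c_Z/2$. The stringy cohomology and the stringy mixed Hodge numbers are
\[
H^*_\st(M)=\bigoplus_ZH^*(Z)\{-c_Z/2\},\qquad h_\st^{a,b;i}(M)=\dim\gr_F^a\gr^W_{a+b}H^i_\st(M).
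\]

\subsection{The main results}

\subsubsection{Cohomology via Soergel bimodules}
Let $\Xi=(X_*\otimes\mathbb Q/\mathbb Z)\times(X^*\otimes\mathbb Q/\mathbb Z)$. In Definition~\ref{defn:N} we attach a bigraded $R^{\otimes k}$-module $\sN_\bz$ to each $\bz\in\Xi^k$. Its definition uses only Soergel bimodules for reflection subgroups of $W$.

\begin{thm}[Theorem~\ref{thm:formula}]
For generic $\bt$, there is an isomorphism of bigraded vector spaces
\[
\gr^WH^*_\st(M_G(\bt))\{h|\Phi^+|-rk\}[rk]\simeq\bigoplus_{\bz\in\Xi^k}(\sN_\bz)_\tors.
\]
\end{thm}

\subsubsection{Mirror symmetry}
The right-hand side does not change when $G$ is replaced by $G^\vee$. This gives our main theorem.

\begin{thm}[Theorem~\ref{thm:mirror}]\label{thm:intro}
Let $G$ be any connected complex semisimple group, and let $\bt\in T^k$ and $\bt^\vee\in(T^\vee)^k$ be generic. Then for all $a,b,i$,
\[
h_\st^{a,b;i}(M_G(\bt))=h_\st^{a,b;i}(M_{G^\vee}(\bt^\vee)).
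\]
\end{thm}

\begin{rmk}
For $\bt$ in the compact torus, nonabelian Hodge theory~\cite{BGM} identifies $M_G(\bt)$ topologically with a moduli space of parabolic Higgs bundles. Summing over $a$ and $b$ then gives the prediction of Hausel--Thaddeus at the level of Betti numbers. We make no claim about the Hodge numbers of the Higgs moduli space, about non-regular monodromy, or about closed surfaces.
\end{rmk}

\subsubsection{Matching the sectors}
After reduction to large characteristic, $H^*_\st(M_G(\bt))$ is a sum of pieces $H_{\bs,\bk}(G)$, indexed by $(\bs,\bk)\in\Xi^k$. Here $\bs$ labels the twisted sector, and $\bk$ is the semisimple part of the monodromy as $\bt$ moves in $T^k$.

\begin{thm}[Theorem~\ref{thm:sectors}]
There are bigraded isomorphisms $H_{\bs,\bk}(G)\simeq H_{\bk,\bs}(G^\vee)$.
\end{thm}

\subsection{An outline of the paper}
The modules $\sN_\bz$ are defined in \S\ref{sec:algebra}. In \S\ref{sec:gluing} we compute the homology of $Y$ by Soergel bimodules. In \S\ref{sec:generic} we recover a generic fiber from this homology; that section uses only the definitions of \S\ref{subsec:stacks}. The theorems above are deduced in \S\ref{sec:mirror}.

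\section{Soergel bimodules on a surface}\label{sec:algebra}
This section is purely algebraic. We introduce the bimodules in \S\ref{subsec:bimod}, glue them along $\Sigma$ in \S\ref{subsec:N}, and check in \S\ref{subsec:dual} that the result is invariant under Langlands duality.

\subsection{Bimodules attached to pairs of torsion points}\label{subsec:bimod}
For $z=(s,\kappa)\in\Xi$, put
\[
\Phi_z=\{\alpha\in\Phi:\langle\alpha,s\rangle=0=\langle\kappa,\alpha^\vee\rangle\text{ in }\mathbb Q/\mathbb Z\},\qquad\Phi_z^+=\Phi_z\cap\Phi^+.
\]
This is a root system, and its Weyl group $W_z^\circ$ fixes $z$. Let $\SBim_z$ be the category of Soergel $R$-bimodules for the Coxeter group $W_z^\circ$~\cite{So}. Let $B_x$, for $x\in W_z^\circ$, be its indecomposable objects, normalized to begin in degree $0$. They lie in even degrees and are free as left $R$-modules. The support of $B_x$ is the union of the graphs of the elements $y\leq x$.

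Call $w\in W$ \emph{minimal from $z'$ to $z$} if $wz'=z$ and $w\Phi_{z'}^+=\Phi_z^+$. Each $W_z^\circ$-coset in $\{w:wz'=z\}$ contains exactly one minimal element, and minimal elements are closed under composition and inversion. Let $R_w$ be $R$ with the right action twisted by $w$. For minimal $w$, conjugation by $R_w$ carries $\SBim_{z'}$ to $\SBim_z$.

Fix $d\geq1$ and put $\sR=\prod_{z\in\Xi[d]}R$. Let $\sB$ be the $\sR$-bimodule with $(z,z')$-component
\[
\bigoplus_{w\text{ minimal from }z'\text{ to }z}\ \ \bigoplus_{x\in W_z^\circ}B_x\otimes_RR_w.
\]

\subsection{Gluing along a surface}\label{subsec:N}
Cut $\Sigma$ along $e=h+1$ disjoint arcs to obtain a disk. The boundary of the disk consists of $m=2e$ \emph{sides}, two for each arc, alternating with $m$ segments of $\partial\Sigma$. Number and orient the sides using the orientation of the disk. The two sides of an arc are glued with opposite orientations.

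Taking graded spaces of $\sR$-bimodule maps, put
\[
E=\End(\sB),\qquad D=\Hom(\sR,\sB\otimes_\sR\sB),\qquad F=\Hom(\sB^{\otimes_\sR m},\sR).
\]
Then $F$ is a right $E^{\otimes m}$-module. Placing one copy of $D$ on the two sides of each arc makes $D^{\otimes e}$ a left $E^{\otimes m}$-module.

Let $S=R^{\otimes2m}$, with one factor for each end of each side. It maps to the center of $E^{\otimes m}$. It acts on $F$ through the quotient $S_F\simeq R^{\otimes m}$ which identifies ends joined by a segment of $\partial\Sigma$. It acts on $D^{\otimes e}$ through the quotient $S_D\simeq R^{\otimes m}$ which identifies ends that are glued. Together, these identifications arrange the $2m$ ends in $k$ cycles. Hence the algebra
\[
\sA=S_F\otimes^L_SS_D
\]
maps to the underived tensor product, which is $R^{\otimes k}$. The cohomology of $\sA$ is an exterior algebra over $R^{\otimes k}$ on $rk$ generators of degree $1$ and weight $2$.

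\begin{defn}\label{defn:N}
We define an $\sA$-module and a bigraded $R^{\otimes k}$-module by
\[
\sC(d)=F\otimes^L_{E^{\otimes m}}D^{\otimes e},\qquad\sN(d)=H^*\cHom_\sA(R^{\otimes k},\sC(d)).
\]
The tensor product is formed in the derived $\infty$-category of $S$-modules, where $F$ is an $(S_F,E^{\otimes m})$-bimodule and $D^{\otimes e}$ is an $(E^{\otimes m},S_D)$-bimodule. The ideal $\mm$ acts on $\sN(d)$ through the first factor of $R^{\otimes k}$.
\end{defn}

The idempotents of $\sR$ label each end of each side by an element of $\Xi[d]$. A labeling contributes to $\sC(d)$ only if it is constant on each of the $k$ cycles. Thus $\sC(d)=\bigoplus\sC_\bz$ and $\sN(d)=\bigoplus\sN_\bz$, with $\bz\in\Xi[d]^k$. The summands do not depend on $d$.

\subsection{Langlands duality}\label{subsec:dual}
Exchanging the two factors gives a $W$-equivariant bijection $z\mapsto z^\vee$ between the sets $\Xi$ for $G$ and for $G^\vee$.

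\begin{lem}\label{lem:dual}
There is a bigraded isomorphism $\sN_\bz(G)\simeq\sN_{\bz^\vee}(G^\vee)$ which preserves the torsion parts.
\end{lem}
\begin{proof}
The positive roots attached to $z^\vee$ are the coroots of $\Phi_z^+$. So the Coxeter groups $W_z^\circ$ and the minimal elements are the same on both sides. A positive definite invariant form gives a $W$-equivariant isomorphism between the two rings $R$. Definition~\ref{defn:N} uses no other data.
\end{proof}

\section{Parabolic character stacks via Soergel bimodules}\label{sec:gluing}
The main result of this section, Theorem~\ref{thm:gluing}, identifies $\sC(d)$ with the homology of a parabolic character stack. We describe the relevant Hecke category in \S\ref{subsec:hecke}. The proof is completed in \S\ref{subsec:proofgluing} by a purity argument.

\subsection{The stacks}\label{subsec:stacks}
Let $d$ be prime to $p$. Write $\wT\to T$ for the $d$-th power map of $T$, and $A$ for its kernel. After choosing primitive $d$-th roots of unity in $\Fqbar$ and in $\kk$, we have $\Xi[d]=T[d]\times\Hom(A,\kk^\times)$.

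For $s\in T[d]$, let $G_s$ and $B_s$ be the centralizers of $s$ in $G$ and $B$. The group $G_s$ may be disconnected, and $B_s$ is a Borel subgroup of $G_s^\circ$. Put $\wB_s=B_s\times_T\wT$ and
\[
\cG=G[d]/G,\qquad\cB=(B[d]/B)\times_{\BB T}\BB\wT=\bigsqcup_{s\in T[d]}\BB\wB_s,\qquad\cX=\cB\times_\cG\cB.
\]
The stack $\cG$ classifies $G$-torsors with an automorphism of order dividing $d$, and its components are of the form $\BB G_s$. Let $b$ be the locally constant function on $\cG$ with value $\dim B_s$ on $\BB G_s$.

We have $\cX=\bigsqcup_{s,s'}\wB_s\backslash G_{s,s'}/\wB_{s'}$, where $G_{s,s'}$ consists of the elements conjugating $s'$ to $s$. By the Bruhat decomposition, the points of $\cX$ are the triples $(s,w,s')$ with $w\in W$ and $ws'=s$. We call $w$ the \emph{relative position}. The stabilizer of such a point is an extension of
\begin{equation}\label{eq:Hw}
H_w=\{(a,a')\in\wT^2:a^d=w(a')^d\}
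\end{equation}
by a connected unipotent group.

\subsubsection{}
As in~\cite[\S2.4]{HL2}, we form the mapping stack of a pair,
\[
Y=\Map(\Sigma,\cG)\times_{\Map(\partial\Sigma,\cG)}\Map(\partial\Sigma,\cB).
\]
Put $\TT=\wT^k$. The map $\cB\to\BB\wT$ induces $Y\to\Map(\partial\Sigma,\BB\wT)=\TT\times\BB\TT$. We denote its first component by $f:Y\to\TT$.

Let $Y_\square=\cB\times_\cG\dots\times_\cG\cB$, with $m$ factors. Mapping stacks turn gluing into fiber products, so the cut system of \S\ref{subsec:N} gives
\begin{equation}\label{eq:cut}
Y=Y_\square\times_{\cX^m}\cX^e,\qquad\TT\times\BB\TT=\BB\wT^m\times_{\BB\wT^{2m}}\BB\wT^m.
\end{equation}
Here $\pi:Y_\square\to\cX^m$ records the $m$ cyclically consecutive pairs. The map $\Delta:\cX^e\to\cX^m$ sends the pair on an arc to the same pair on one of its sides and to the reversed pair on the other.

\begin{thm}\label{thm:gluing}
There is an equivalence of commutative algebras $\sA\simeq C^*(\TT\times\BB\TT)$, and an equivalence of $\sA$-modules
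\[
\sC(d)\simeq C^*(Y,\omega_Y\{-hb\}).
\]
\end{thm}

\subsection{The Hecke category}\label{subsec:hecke}
Let $\cS$ be the category of semisimple complexes on $\cX$, with its graded spaces of maps $\Hom^\bullet$. It is monoidal under $a*a'=p_{13!}(p_{12}^*a\otimes p_{23}^*a')$. The unit is $\one=\delta_!\kk$, where $\delta:\cB\to\cX$ is the diagonal, a finite map. The map $p_{13}$ is a finite gerbe followed by a projective map, so $p_{13!}=p_{13*}$.

The group $A\times A$ acts on every object of $\cS$. Hence $\cS=\bigoplus{}_z\cS_{z'}$, where for $z=(s,\kappa)$ and $z'=(s',\kappa')$ the summand lives on $G_{s,s'}$ and has character $(\kappa,\kappa'^{-1})$. The part supported on $G_s^\circ$ is a monodromic Hecke category of a connected reductive group. We need the following facts about it.

\begin{thm}[{Lusztig--Yun~\cite[\S\S3--9]{LY}}]\label{thm:LY}
Fix $s$, and consider the part of $\cS$ supported on $G_s^\circ\subset G_{s,s}$.
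\begin{enumerate}
\item The simple objects $\IC_w$ with labels $(z,z')$ are indexed by the $w$ in the Weyl group of $G_s^\circ$ with $wz'=z$. They fall into orthogonal blocks, one for each $W_z^\circ$-coset, and convolution of blocks follows multiplication of cosets.
\item With the usual normalization, $\IC_w*\IC_{w'}\simeq\IC_{ww'}$ for composable minimal elements. In particular, these objects are invertible.
\item The block $\cS_z^\circ$ of the coset $W_z^\circ$ is monoidally equivalent to $\SBim_z$, compatibly with shifts and with the two actions of $R$.
\item The space $\Hom^\bullet$ between two pure complexes of weight $0$ is pure.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:V}
There is a functor $\VV$ from $\cS$ to graded $\sR$-bimodules with the following properties.
\begin{enumerate}
\item It induces $R\otimes R$-linear isomorphisms on graded spaces of maps.
\item We have $\VV(\cP)\simeq\sB$, where $\cP$ is a sum of one shift of each simple perverse sheaf on $\cX$.
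\item We have $\VV(\one)\simeq\sR$, and there is a natural isomorphism $\VV(a*a')\simeq\VV(a)\otimes_\sR\VV(a')$.
\end{enumerate}
Moreover, Theorem~\ref{thm:LY}(iv) holds on all of $\cX$.
\end{prop}
We do not assert that the isomorphism in (iii) is associative, and we will not need this.

\begin{proof}
Let $w$ be minimal from $z'$ to $z$. Write $w=w_1w_2$, where $w_1$ lies in the Weyl group of $G_s^\circ$ and $w_2$ conjugates $(s',B_{s'})$ to $(s,B_s)$. Both factors are minimal. A lift of $w_2$ defines an isomorphism $\BB\wB_{s'}\simeq\BB\wB_s$ over $\cG$. The simple object on its graph with right label $z'$ is invertible, and convolution with it is transport of structure. Let $\cJ_w$ be the convolution of $\IC_{w_1}$ with this object.

The variety $G_{s,s'}$ is the disjoint union of the cosets $G_s^\circ w_2$. Theorem~\ref{thm:LY} therefore gives the purity statement, as well as
\[
{}_z\cS_{z'}=\bigoplus_{w\text{ minimal}}\cS_z^\circ*\cJ_w,\qquad\cJ_w*\cJ_{w'}\simeq\cJ_{ww'}.
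\]
Identify $\cS_z^\circ$ with $\SBim_z$, and put $\VV(a*\cJ_w)=a\otimes_RR_w$. There are no maps between bimodules belonging to different cosets, since they are free over $R$ and their supports have no common component. This proves (i) and (ii).

For (iii), it suffices to show that conjugation by $\cJ_w$ and by $R_w$ are isomorphic as functors $\SBim_{z'}\to\SBim_z$. Both induce $w$ on the endomorphism ring $R$ of the unit, because the two actions of $R$ on the stalk of $\cJ_w$ at $w$ differ by $w$. So they differ by an $R\otimes R$-linear graded autoequivalence $\phi$ of $\SBim_z$ with $\phi(R)\simeq R$.

Let $O=R\otimes_{R^{W_z^\circ}}R$. Up to shift, this is the only indecomposable object with full support. As $\phi$ preserves annihilators, $\phi(O)$ is a shift of $O$. The shift is trivial because $\Hom(R,O)$ is nonzero and bounded below. The forgetful functor from $\SBim_z$ to bimodules is $\Hom(O,-)$, so it is isomorphic to its composite with $\phi$. It is also fully faithful, and hence $\phi\simeq\mathrm{id}$.
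\end{proof}

\subsection{Purity and gluing}\label{subsec:proofgluing}
Proposition~\ref{prop:V} concerns ordinary categories. The weight grading lifts it to the level of complexes.

\begin{lem}\label{lem:pure}
Let $S$ be a pure commutative algebra in $\Vect^\gr$. Taking cohomology identifies pure algebras in $S$-modules, and pure bimodules over them, with their classical graded counterparts.
\end{lem}
\begin{proof}
The complexes for which $H^i$ has weights $\geq i$ form the connective part of a $t$-structure. It is closed under tensor products, and the heart consists of the pure objects. Let $N_1,\dots,N_n,N$ be pure $S$-modules. Then $N_1\otimes^L_S\dots\otimes^L_SN_n$ is connective, so the space of maps from it to $N$ is the discrete set of $S$-multilinear maps. Thus pure $S$-modules span the classical colored operad of graded modules.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:gluing}}
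By purity, $S$, $S_F$ and $S_D$ are the cochain algebras of the three classifying stacks in the second fiber product of~\eqref{eq:cut}. The map $\BB\wT^m\to\BB\wT^{2m}$ is a torus torsor. Hence the pushforward of the constant sheaf is the Koszul complex on its Chern classes, and its formation commutes with base change. This shows that the natural map $\sA\to C^*(\TT\times\BB\TT)$ is an equivalence.

For the second assertion we work over one component of $\cG$, so that $b$ is constant. Put $\cD=\Delta_!\kk$ and $\cK=\pi_*\omega$. Both maps are representable, so these complexes are constructible. Graded sheaves on $\cX^m$ form an $S$-linear category, in which $S_D$ acts on $\cD$ and $S_F$ acts on $\cK$. Base change gives
\[
C^*(Y,\omega_Y)\simeq\cHom(\cD,\cK).
\]
This is an equivalence of $\sA$-modules, by the compatibility of base change with the projection formula in the six-functor formalism.

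Make $\cP$ pure of weight $0$, and put $\cP_m=\cP^{\boxtimes m}$. Composition is a map of $\sA$-modules
\begin{equation}\label{eq:compose}
\cHom(\cP_m,\cK)\otimes^L_{\cEnd(\cP_m)}\cHom(\cD,\cP_m)\longrightarrow\cHom(\cD,\cK).
\end{equation}
We claim that it is an equivalence, which may be checked after forgetting the grading. Since $\cX$ has finitely many points, every simple perverse sheaf on $\cX^m$ is an external product. So $\cK$ lies in the thick subcategory generated by $\cP_m$, and for $\cP_m$ in place of $\cK$ the claim is clear.

We now compute the three terms. By the K\"unneth formula, $H^*\cEnd(\cP_m)=E^{\otimes m}$. Proper base change identifies $\delta^*(\cP^{*m})$ with the pushforward of $\pi^*\cP_m$ along the first projection $Y_\square\to\cB$. Since $\kk_\cB=\omega_\cB\{b\}$, adjunction gives
\[
\Hom^\bullet(\cP^{*m},\one)=\Hom^\bullet(\cP_m,\cK)\{b\}.
\]
The map $(p_{12},p_{23})$ is smooth of relative dimension $b$. Applying base change to $\delta^!p_{13*}$, once for each arc, we get
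\[
\Hom^\bullet(\one,\cP*\cP)^{\otimes e}=\Hom^\bullet(\cD,\cP_m)\{-eb\}.
\]
Both identifications are $E^{\otimes m}$-linear. Convolution preserves purity. By Proposition~\ref{prop:V}, applied with any fixed bracketing of $\cP^{*m}$, the two left-hand sides are therefore pure and isomorphic to $F$ and $D^{\otimes e}$ as $E^{\otimes m}$-modules. The actions of $S_F$ and $S_D$ agree as well, since these rings are quotients of $S$.

Lemma~\ref{lem:pure} now identifies the source of~\eqref{eq:compose}, as an $\sA$-module, with $\sC(d)\{(e-1)b\}$. Since $e-1=h$, this proves the theorem. \qed

\section{Generic monodromy via Koszul duality}\label{sec:generic}
We next recover a generic fiber of $f:Y\to\TT$ from $C^*(Y,\omega_Y)$. The essential point is Theorem~\ref{thm:lisse}, whose proof concludes in \S\ref{subsubsec:prooflisse}. It is combined with Koszul duality in \S\ref{subsec:mellin}.

\subsection{The torsion part of the direct image}
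The complex $\cF=f_*\omega_Y$ is bounded below and has constructible cohomology. Put $\cF^i={}^pH^i(\cF)$. Evaluation at a point of the first boundary circle gives a map $Y\to\BB G$, through which $R^W$ acts on $\cF^\bullet$. Let $\cF^i_\tors\subset\cF^i$ be the kernel of a high power of $\mm$. It is well defined because $\cF^i$ has finite length. We call a point of $\TT$ generic if its image in $T^k$ is.

\begin{thm}\label{thm:lisse}
The perverse sheaf $\cF^i_\tors$ is a shifted local system on all of $\TT$, and it becomes unipotent after pullback along an isogeny of degree prime to $p$. Over the generic locus it is equal to $\cF^i$.
\end{thm}

Let $\xi=(\xi_1,\dots,\xi_k)$ be a character of $\TT$. Call a simple perverse sheaf on $\TT$ \emph{$\xi$-negligible} if it is equivariant for translation by some cocharacter $\lambda$ with $\langle\xi,\lambda\rangle\neq0$. Call a complex $\xi$-negligible if all its perverse constituents are. Subquotients of a $\Gm$-equivariant perverse sheaf are equivariant, so any complex equivariant for such a $\lambda$ is $\xi$-negligible. We will show that $\cF^i_\tors$ is $\xi$-negligible for every $\xi\neq0$.

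\subsection{Weyl group symmetry}
We first reduce to dominant $\xi$.

\begin{lem}\label{lem:W}
For $w\in W^k$, there is an $R^W$-linear isomorphism $w^*\cF^\bullet\simeq\cF^\bullet$.
\end{lem}
\begin{proof}
The map $Y\to\TT\times\Map(\Sigma,\cG)$ is a base change of the $k$-th power of
\[
\rho:\Map(S^1,\cB)\to\wT\times\Map(S^1,\cG),
\]
and $R^W$ acts through the cohomology of $\Map(\Sigma,\cG)$. So it suffices to show that $\rho_*\omega$ is invariant under $W$, acting on $\wT$.

The summand of $\rho_*\omega$ indexed by $s$ is obtained from the pushforward of $\omega$ along the map of adjoint quotients $B_s/B_s\to T\times G_s^\circ/G_s^\circ$. One pulls it back to $\wT$ and pushes it forward to $G_s/G_s$. The map of adjoint quotients is proper and small, because the Grothendieck--Springer map is. It is generically injective, and its image consists of the pairs $(t,x)$ such that the semisimple part of $x$ is conjugate to $t$. The pushforward is thus a shifted intersection complex of this image. In particular, it does not change if $B_s$ is replaced by another Borel subgroup of $G_s^\circ$ containing $T$. Hence $w\in W$ carries the summand indexed by $s$ to the summand indexed by $ws$.
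\end{proof}

\subsection{Regluing along an arc}\label{subsec:reglue}
Choose a point $x_c\in\cX$ for each arc $c$, with relative position $w_c$. Let $Y_x\subset Y$ be the corresponding stratum, and let $Y'_x\subset Y_\square$ be the locus on which the two sides of $c$ map to $x_c$ and to its reverse. On $Y'_x$ there are two $\Aut(x_c)$-torsors for each $c$. By~\eqref{eq:cut}, the stack $Y_x$ classifies isomorphisms between them. Let $Y''_x$ classify isomorphisms between the induced $H_{w_c}$-torsors, with $H_{w_c}$ as in~\eqref{eq:Hw}. We obtain maps
\[
Y_x\longrightarrow Y''_x\longrightarrow Y'_x.
\]
The first is a torsor under a connected unipotent group scheme. The second is a torsor under the commutative group $\prod_cH_{w_c}$. The map $f$ factors through $Y''_x$, since it involves only the $\wT$-torsors along the boundary.

Suppose that the arc $c$ joins the boundary circles $i(c)$ and $j(c)$, which may coincide. Let $Y_\xi$ be the union of the strata on which $\xi_{i(c)}=w_c\xi_{j(c)}$ for every $c$.

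\begin{lem}\label{lem:negligible}
If $Y_x$ is not contained in $Y_\xi$, then $f_*\omega_{Y_x}$ is $\xi$-negligible.
\end{lem}
\begin{proof}
Up to a shift, $f_*\omega_{Y_x}=f_*\omega_{Y''_x}$. Choose an arc $c$, with $i=i(c)$ and $j=j(c)$, and a cocharacter $\mu$ of $\wT$ such that $\langle\xi_i,w_c\mu\rangle\neq\langle\xi_j,\mu\rangle$. Let $\Gm$ act on $Y''_x$ through the cocharacter $(w_c\mu,\mu)$ of $H_{w_c}$.

Since $\Sigma$ is oriented, its boundary crosses $c$ in opposite directions at the two ends. So, up to a common sign, this action translates the $i$-th monodromy by $w_c\mu$ and the $j$-th by $-\mu$. Thus $f$ is equivariant for a cocharacter of $\TT$ which pairs nontrivially with $\xi$.
\end{proof}

\subsection{Reduction to a Levi subgroup}

\begin{lem}\label{lem:levi}
Suppose that $\xi\neq0$ and that every $\xi_j$ is dominant. Then $Y_\xi$ is closed in $Y$, and ${}^pH^\bullet(f_*\omega_{Y_\xi})$ has no $\mm$-torsion.
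\end{lem}
\begin{proof}
The arcs connect all boundary circles, and a $W$-orbit contains only one dominant weight. So $Y_\xi$ is empty unless $\xi_1=\dots=\xi_k$, which we now assume. Let $P\supset B$ be the parabolic subgroup whose Levi factor $L\supset T$ has Weyl group $\mathrm{Stab}_W(\xi_1)$. Then $L\neq G$, and $Y_\xi$ is the closed locus on which all relative positions lie in $B\backslash P/B$.

Put $\cG_P=P[d]/P$. Define $\cG_L$, $\cB_L$ and $Y_L$ as in \S\ref{subsec:stacks}, with $L$ in place of $G$. By~\eqref{eq:cut}, $Y_\xi$ is the mapping stack for the pair $\cB\to\cG_P$. Since $\cB=\cG_P\times_{\cG_L}\cB_L$, the map $Y_\xi\to Y_L$ is a base change of $\Map(\Sigma,\cG_P)\to\Map(\Sigma,\cG_L)$. The surface $\Sigma$ is homotopy equivalent to a wedge of $e$ circles. So the latter map is a disjoint union of maps $P_s^e/P_s\to L_s^e/L_s$, where the subscript denotes the centralizer of $s$. Each of these is an affine space bundle followed by a gerbe for a connected unipotent group. Therefore $f_*\omega_{Y_\xi}$ and $f_*\omega_{Y_L}$ agree up to a shift over each component of $\cG_L$, compatibly with $R^W$.

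It remains to treat $\cF_L^\bullet={}^pH^\bullet(f_*\omega_{Y_L})$. We use the coaction argument known from Duflot's bound on depth in equivariant cohomology. Choose a nonzero cocharacter $\mu$ of $\wT$ with central image in $L$. It defines an action $a:\BB\Gm\times Y_L\to Y_L$ over $\TT$. The map $a$ differs from the projection by an automorphism of the source, so $a^*\omega\simeq\mathrm{pr}^*\omega$. We obtain
\[
a^*:\cF_L^\bullet\to\cF_L^\bullet\otimes\kk[u],\qquad\kk[u]=H^*(\BB\Gm).
\]
This is injective, as one sees by restricting to the base point of $\BB\Gm$.

Let $\sigma\in\mm$ be a positive definite rational invariant quadratic form. Then $a^*\sigma$ is a polynomial in $u$ whose leading term is a nonzero multiple of $\sigma(\mu)u^2$. Since $\sigma(\mu)\neq0$, it acts injectively on $\cF_L^\bullet\otimes\kk[u]$. Hence $\sigma$ acts injectively on $\cF_L^\bullet$.
\end{proof}

\subsubsection{Completing the proof of Theorem~\ref{thm:lisse}}\label{subsubsec:prooflisse}
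Let $\xi\neq0$ be dominant. By Lemma~\ref{lem:negligible}, the $R^W$-linear map ${}^pH^\bullet(f_*\omega_{Y_\xi})\to\cF^\bullet$ becomes an isomorphism in the quotient by the Serre subcategory of $\xi$-negligible perverse sheaves. The quotient functor is exact, so Lemma~\ref{lem:levi} shows that $\cF^i_\tors$ is $\xi$-negligible. By Lemma~\ref{lem:W}, the same holds for every $\xi\neq0$.

Consider a simple constituent of $\cF^i_\tors$. We have shown that the cocharacters for which it is equivariant do not lie in a hyperplane. So it is equivariant for an isogeny $\Gm^{rk}\to\TT$. It is therefore a shifted local system which becomes constant under this isogeny. The $p$-part of the isogeny is radicial and can be omitted. This proves the first assertion.

Now consider a point of $Y$ over a generic $\bt$. Its stabilizer has finite kernel to the centralizer $T$ of the first boundary monodromy. If it had positive dimension, the local system would reduce to a proper Levi subgroup $L\supset T$. The relation in $\pi_1(\Sigma)$ would then give $\prod_jw_j(t_j)\in[L,L]$ for some $w_j\in W$, which is excluded. So the preimage of the generic locus has finite stabilizers and bounded cohomology. Hence $\mm$ acts nilpotently there, which proves the second assertion. \qed

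\subsection{Koszul duality as a Mellin transform}\label{subsec:mellin}
Let $\cL_n$ be the mixed unipotent local system on $\TT$ whose fiber consists of the polynomials of degree at most $n$ on $H_1(\TT,\kk)$, with monodromy acting by translation. For a mixed complex $\mathcal E$ on $\TT$, put
\[
\Mel^i(\mathcal E)=\varprojlim_nH^i(\TT,\mathcal E\otimes\cL_n^\vee),
\]
where the limit is taken in each weight. This is the graded form of the Mellin transform completed at the trivial character. We use the following theorem of Gabber and Loeser~\cite[Theorem 3.4.1]{GL}: \emph{if $\mathcal E$ is perverse, then $\Mel^i(\mathcal E)=0$ for $i\neq0$.} Their statement concerns the ungraded limit, which contains the graded one.

\begin{prop}\label{prop:fiber}
Suppose that every $\cF^i_\tors$ is unipotent, and let $\tilde\bt\in\TT$ be generic. Then there is a bigraded isomorphism
\[
\big(H^*\cHom_{C^*(\TT\times\BB\TT)}(R^{\otimes k},C^*(Y,\omega_Y))\big)_\tors\simeq H^*(f^{-1}(\tilde\bt),\omega)[rk].
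\]
The same holds for each union of components of $Y$.
\end{prop}
\begin{proof}
Since $C^*(\TT\times\BB\TT)=C^*(\TT)\otimes R^{\otimes k}$, the Hom complex on the left is $\cHom_{C^*(\TT)}(\kk,C^*(Y,\omega_Y))$. Each $\cL_n$ is an iterated extension of constant sheaves, so
\[
\cHom_{C^*(\TT)}\big(C^*(\TT,\cL_n),C^*(Y,\omega_Y)\big)\simeq\cHom(f^*\cL_n,\omega_Y).
\]
Moreover, $\varinjlim C^*(\TT,\cL_n)\simeq\kk$ by the polynomial Poincar\'e lemma. We pass to the limit over $n$. There is no $\varprojlim^1$ term, since the cohomology groups are finite-dimensional. This identifies the left-hand side with $\Mel^\bullet(\cF)_\tors$.

By the theorem of Gabber and Loeser, $\Mel^0$ is exact on perverse sheaves and $\Mel^i(\cF)=\Mel^0(\cF^i)$. This applies to our bounded below complex because each $\Mel^i$ depends only on a bounded truncation. An exact functor preserves the kernel of each power of $\mm$, so
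\[
\Mel^i(\cF)_\tors=\Mel^0(\cF^i_\tors).
\]

Let $\iota$ be the inclusion of $\tilde\bt$. We have $\Mel^\bullet(\kk_\TT)=\kk[-rk](-rk)$ and $\iota^!\kk_\TT=\kk[-2rk](-rk)$. By d\'evissage, $\Mel^\bullet$ and $\iota^![rk]$ have the same bigraded dimension on every mixed unipotent local system. By Theorem~\ref{thm:lisse}, near $\tilde\bt$ the perverse cohomology sheaves of $\cF$ are the shifted local systems $\cF^i_\tors$. Hence $\Mel^\bullet(\cF)_\tors\simeq H^*(\iota^!\cF)[rk]$. Finally, $\iota^!\cF=C^*(f^{-1}(\tilde\bt),\omega)$ by base change.
\end{proof}

\section{Mirror symmetry for character varieties}\label{sec:mirror}
We now prove the results of the introduction. In \S\ref{subsec:inertia} we identify the generic fiber of $f$ with the inertia stack, and show that its Hodge numbers are determined by weights. The main theorem follows in \S\ref{subsec:main}, and its refinement in \S\ref{subsec:sectors}.

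\subsection{The inertia stack}\label{subsec:inertia}
Let $f:Y^\flat\to T^k$ be defined like $f:Y\to\TT$, with $B_s$ in place of $\wB_s$. This makes sense over $\mathbb C$ as well. The stack $Y$ is a finite gerbe over $Y^\flat\times_{T^k}\TT$, and finite gerbes do not change cohomology.

Let $\bt$ be generic and $M=M_G(\bt)$. Suppose that $d$ kills all stabilizers of $M$. A local system in $M$ has a unique invariant $B$-reduction along the $j$-th circle with $T$-monodromy $t_j$, and every automorphism preserves this reduction. Hence the fiber of $Y^\flat$ over $\bt$ is $IM$.

Let $Z$ be a component of $IM$ over $\BB G_s$, and let $\Phi_s$ be the root system of $G_s^\circ$. Then $Z$ parametrizes $G_s$-local systems with finite automorphism groups and fixed regular semisimple boundary classes. So $\dim Z=(2g-2)r+h|\Phi_s|$. Since $b=r+|\Phi_s|/2$, we get
\begin{equation}\label{eq:age}
\dim Z-hb=-c_Z/2+h|\Phi^+|-rk.
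\end{equation}
Thus the shift in Theorem~\ref{thm:gluing} accounts for the ages.

The next lemma adapts the argument of~\cite{M}.

\begin{lem}\label{lem:Tate}
Over $\mathbb C$, we have $h_\st^{a,b;i}(M)=0$ for $a\neq b$.
\end{lem}
\begin{proof}
By Poincar\'e duality, it suffices to show that $H_c^*(IM)$ is of Hodge--Tate type. This can be checked on strata. Apply the construction of \S\ref{subsec:reglue} to $Y^\flat$. Then $Y''_x\to Y'_x$ is a $T^e$-torsor, and it suffices to consider the fiber of $Y''_x$ over $\bt$.

Fix the first of the $m$ flags. Each component of $(G/B)^s$ is a flag variety of $G_s^\circ$. So $Y'_x$ is either empty or of the form $V/B_s$, where $V$ is the variety of closed chains of Borel subgroups of $G_s^\circ$ which start at $B_s$ and have prescribed relative positions. Deodhar's decomposition~\cite{D} stratifies $V$ by products of a torus and an affine space.

Torus torsors on such a product are trivial. So the pullback of $Y''_x$ to $V$ is stratified by products of the same kind. A map from such a product to $T^k$ is a translate of a homomorphism on the torus factor. The fiber over $\bt$ is therefore stratified by products of tori and affine spaces, and its compactly supported cohomology is of Hodge--Tate type. This property passes to the quotient by the connected solvable group $B_s$.
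\end{proof}

\subsection{Stringy cohomology via Soergel bimodules}\label{subsec:main}

\begin{thm}\label{thm:formula}
For generic $\bt\in T(\mathbb C)^k$, there is a bigraded isomorphism
\[
\gr^WH^*_\st(M_G(\bt))\{h|\Phi^+|-rk\}[rk]\simeq\bigoplus_{\bz\in\Xi^k}(\sN_\bz)_\tors.
\]
\end{thm}
\begin{proof}
Let $d_0$ be any positive integer killing all stabilizers of $M=M_G(\bt)$. Spread $\bt$, $M$ and the components of $IM$ out over a finitely generated subring of $\mathbb C$. We reduce at a sufficiently general closed point, of characteristic $p\nmid d_0\ell|W|$. Then $\bt$ remains generic, the components of the inertia stack remain smooth of the same dimension, and $d_0$ still kills the stabilizers. The dimensions of the weight-graded pieces of their cohomology are also unchanged, by the comparison of Hodge and Frobenius weights~\cite{De}. So we may work over $\Fqbar$.

Let $d$ be a multiple of $d_0$ which is prime to $p$. The components of $Y$ for $d$ on which the order of the automorphism does not divide $d_0$ have empty fiber over $\bt$. By Theorem~\ref{thm:lisse}, they do not contribute to $\cF^\bullet_\tors$. Hence $\cF^\bullet_\tors$ for $d$ is the pullback of $\cF^\bullet_\tors$ for $d_0$ along the $(d/d_0)$-th power map. It is nonzero in only finitely many degrees. By the same theorem, we can therefore choose $d$ so that it is unipotent.

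Theorem~\ref{thm:gluing} and Proposition~\ref{prop:fiber} now give
\[
\sN(d)_\tors\simeq H^*(IM,\omega\{-hb\})[rk]=\bigoplus_ZH^*(Z)\{\dim Z-hb\}[rk].
\]
By~\eqref{eq:age}, this is the asserted formula with $\Xi[d]$ in place of $\Xi$. Since $d_0$ may be replaced by any multiple, the formula holds for a cofinal set of $d$. The left-hand side of the theorem is finite-dimensional and independent of $d$, so the sum over $\Xi[d]^k$ stabilizes.
\end{proof}

\begin{thm}\label{thm:mirror}
For generic $\bt$ and $\bt^\vee$, the stacks $M_G(\bt)$ and $M_{G^\vee}(\bt^\vee)$ have the same stringy mixed Hodge numbers.
\end{thm}
\begin{proof}
The numbers $r$ and $|\Phi^+|$ are the same for both groups. By Theorem~\ref{thm:formula} and Lemma~\ref{lem:dual}, the spaces $\gr^W_jH^i_\st$ have the same dimension for all $i$ and $j$. By Lemma~\ref{lem:Tate}, these dimensions determine the mixed Hodge numbers.
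\end{proof}

\subsection{Matching the sectors}\label{subsec:sectors}
We keep the reduction to $\Fqbar$ and the integer $d$ from the proof of Theorem~\ref{thm:formula}. An automorphism of a local system in $M$ acts on the flags at the punctures through a tuple $\bs\in T[d]^k$, which is locally constant on $Y^\flat$. The local system $\cF^\bullet_\tors$ is pulled back from its analog for $Y^\flat\to T^k$. The latter is thus a direct sum, over the characters $\bk$ of $A^k$, of unipotent local systems twisted by the Kummer sheaves $\cL_\bk$. Taking fibers at $\bt$, we obtain
\[
H^*_\st(M_G(\bt))=\bigoplus_{(\bs,\bk)\in\Xi^k}H_{\bs,\bk}(G),
\]
where the summands outside $\Xi[d]^k$ are zero by definition.

\begin{thm}\label{thm:sectors}
We have $H_{\bs,\bk}(G)\{h|\Phi^+|-rk\}[rk]\simeq(\sN_{(\bs,\bk)})_\tors$ as bigraded vector spaces. Consequently, $H_{\bs,\bk}(G)\simeq H_{\bk,\bs}(G^\vee)$.
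\end{thm}
\begin{proof}
Outside $\Xi[d]^k$ both sides vanish, by the proof of Theorem~\ref{thm:formula}. The equivalence of Theorem~\ref{thm:gluing} respects the label $\bs$ by construction. It remains to follow $\bk$.

Let $a\in A$ act at the initial end of a side, and suppose that this end lies on the $j$-th circle. This is an automorphism of the identity map of $\cX^m$. Composing the gluing isomorphism in~\eqref{eq:cut} with it gives an automorphism of $Y$ over $Y^\flat$, namely the deck transformation by $a^{\pm1}$ in the $j$-th factor. The sign is the same for all sides. On $\cHom(\cD,\cK)$ this automorphism acts through the action of $a$ on $\cK$, hence by $\kappa_j(a)^{\pm1}$ on the summand $\sC_{(\bs,\bk)}$.

So the summands $\sC_{(\bs,\bk)}$ have the same cohomology as the isotypic summands for deck transformations, up to inverting all $\kappa_j$ simultaneously. This inversion does not change $\sN_{(\bs,\bk)}$. Both decompositions are decompositions of $\sA$-modules, so inclusion followed by projection identifies corresponding summands. The isotypic summands are the homologies of $Y^\flat$ with coefficients in $f^*\cL_\bk^\vee$. The proof of Proposition~\ref{prop:fiber}, applied to each of them, gives the first assertion. The second follows from Lemma~\ref{lem:dual}.
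\end{proof}

\begin{rmk}
The summand $H_{0,0}(G)$ is the part of the ordinary cohomology of $M_G(\bt)$ with unipotent monodromy. By Theorem~\ref{thm:sectors}, it depends only on the Coxeter group $W$. For example, it is the same for $Sp_{2n}$ and $SO_{2n+1}$.
\end{rmk}

\end{document}
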